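\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[margin=70pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{innerdefi}{Definition}
\newenvironment{introdefi}[1]{\renewcommand\theinnerdefi{#1}\innerdefi}{\endinnerdefi}
\theoremstyle{plain}
\newtheorem{innerthm}{Theorem}
\newenvironment{introthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\numberwithin{equation}{section}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cL}{\mathcal L}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
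\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Adapted moduli and the window frame conjecture]{Adapted Moduli of Long Tubes and the Window Frame Conjecture for the Renormalized Volume Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Weil--Petersson gradient flow of the renormalized volume deforms a convex co-compact hyperbolic $3$-manifold with incompressible boundary for all time. It is known to converge when the manifold is acylindrical. Bridgeman, Brock and Bromberg conjectured that, in general, it pinches a simple closed curve of the boundary if and only if the curve belongs to the window frame.

We prove this conjecture and find the rate at which each curve of the frame is pinched. We also show that every flow line converges in the Weil--Petersson completion of Teichm\"uller space. In the limit the acylindrical pieces have totally geodesic boundary and the windows are Fuchsian. The main tool is the adapted modulus of a curve. In analogy with Giovannini's adapted renormalized volume, it is obtained from the modulus of a quotient torus by removing the terms that diverge under pinching.
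\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Results}

A $3$-manifold that carries one complete hyperbolic metric of infinite volume usually carries many, and one would like to find the smallest. If there are no essential discs or annuli, the answer is the metric whose convex core has totally geodesic boundary. In the presence of essential annuli there is in general no such metric. For incompressible boundary, Storm \cite{St} proved that the infimum of the convex core volume is half the simplicial volume of the double. This is the volume of the acylindrical pieces that remain after cutting along a canonical family of annuli. We show here that a natural flow finds these annuli from every initial metric.

Throughout, $N$ is a compact connected orientable $3$-manifold with non-empty \emph{incompressible} boundary, whose interior admits a convex co-compact hyperbolic structure. The space $CC(N)$ of these structures is identified with the Teichm\"uller space $\mathcal T(\partial N)$ by sending $M=\HH^3/\Gamma$ to its conformal boundary $X=\Omega(\Gamma)/\Gamma$. The components of $\Omega(\Gamma)$ are quasidiscs. The Schwarzian derivatives of their Riemann maps define a holomorphic quadratic differential $\phi$ on $X$, which is the differential of the \emph{renormalized volume} $V_R$.

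\begin{thm}[\cite{TT,KS}]
For every Beltrami differential $\mu$ on $X$ we have $dV_R(\mu)=\re\int_X\phi\mu$.
\end{thm}

If $\rho$ is the hyperbolic area form of $X$, the negative Weil--Petersson gradient of $V_R$ is therefore $-\bar\phi/\rho$. We call its integral curves $M_t$ \emph{flow lines}. Bridgeman, Brock and Bromberg showed in \cite{BBB1} that they are defined for all $t\ge0$, and used them to compute the infimum of $V_R$. In \cite{BBB2} they proved that, in the relatively acylindrical case, a flow with surgeries converges to the structure with totally geodesic boundary. Bridgeman, Bromberg and Vargas Pallete \cite{BBV} then proved that in this case the flow converges without surgeries.

For general $N$, the essential annuli are organized by the characteristic submanifold $\Sigma$. The boundary curves of $\Sigma\cap\partial N$ form Thurston's \emph{window frame} (see Section \ref{ss:windows}). We write $\ell_M(\gamma)$ for the length in $M$ of the geodesic homotopic to $\gamma$.

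\begin{conj}[{\cite[Conjecture 1.3 of the arXiv version]{BBB2}}]\label{conj}
Let $M_t$ be a flow line and $\gamma$ an essential simple closed curve on $\partial N$. Then $\ell_{M_t}(\gamma)\to0$ if and only if $\gamma$ lies in the window frame.
\end{conj}

Our approach shares with Giovannini's work on compressible boundary \cite{Gi} the use of the Schwarzian on long tubes. On a long compressible tube of core length $\ell$, the Schwarzian is close to a rotation-invariant differential \cite{CG}, whose divergent part is the differential of $-\pi^3/\ell$. She cancels these terms. The resulting \emph{adapted renormalized volume} has bounded differential and stays at bounded distance from the convex core volume. We apply an analogous subtraction to incompressible tubes. There the volume does not diverge, but the modulus of a quotient torus does, and the divergent terms are again multiples of $1/\ell$.

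Let $\gamma\in\Gamma$ represent a primitive closed curve on $\partial N$. Its \emph{valence} $k$ is the number of components of $\Omega(\Gamma)$ that it preserves. Let $\ell_1,\dots,\ell_k$ be its translation lengths in their hyperbolic metrics, and let $\cL$ be its complex length, with the branch fixed in Section \ref{ss:def}.

\begin{introdefi}{\ref{def:D}}
The \emph{adapted modulus} of $\gamma$ is
\[D(\gamma)=\re\frac{2\pi}{\cL}-\sum_{j=1}^k\frac{\pi}{\ell_j}.\]
\end{introdefi}

Like the adapted renormalized volume, it is controlled by the convex core volume $V_C$.

\begin{introthm}{\ref{thm:bounded}}
There is a universal constant $C$ such that $0\le D(\gamma)\le Ck\,(V_C(M)+|\chi(\partial N)|)$.
\end{introthm}

Along the flow, $\cL$ and the $\ell_j$ satisfy an explicit system of differential equations, with errors bounded in terms of $D$ (Proposition \ref{prop:ode}). The idea of following the ratio $\cL/\ell$ of a short curve by a model equation is due to \cite{BBV}. Our model opens a tube of valence one and pinches a tube of valence at least three.

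For valence two the model has a line of equilibria, and the moduli $\pi/\ell_j$ drift along it with speed comparable to $D$. This case contains both curves of the frame and curves inside a window. Since $D\ge0$, the drift is towards pinching for both. We separate them by showing that $D$ is bounded below on the frame, and that it is integrable in time inside a window (Theorem \ref{thm:quadratic}). This proves Conjecture \ref{conj}, with rates.

\begin{introthm}{\ref{thm:main}}
Let $M_t$ be a flow line and $\gamma$ an essential simple closed curve on $\partial N$, of valence $k$.
\begin{enumerate}
\item If $\gamma$ is not in the window frame, then $\liminf_{t\to\infty}\ell_{M_t}(\gamma)>0$.
\item If $\gamma$ is in the window frame and $k=2$, then $t\,\ell_{M_t}(\gamma)$ stays between two positive constants as $t\to\infty$.
\item If $\gamma$ is in the window frame and $k\ge3$, then $\frac1t\log\ell_{M_t}(\gamma)\to-\frac12+\frac2{k^2}$.
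\end{enumerate}
\end{introthm}

Curves of the frame have $k\ge2$, so these cases are exhaustive. We can also describe the limit of the flow.

\begin{introthm}{\ref{thm:limit}}
The conformal boundary of every flow line converges in the Weil--Petersson completion of $\mathcal T(\partial N)$ to a point of the stratum of the window frame. The horizontal boundary groups of the $I$-bundles of $\Sigma$ converge to Fuchsian groups. On each acylindrical piece of $N\setminus\Sigma$, the limit is the structure with totally geodesic boundary.
\end{introthm}

For acylindrical $N$ this recovers the result of \cite{BBV}. At the other extreme, it shows that every flow line in quasi-Fuchsian space converges to a Fuchsian manifold (Corollary \ref{cor:qf}).

\subsection{Outline of the paper}
Section \ref{s:prelim} collects what we need about the flow, windows, thin tubes and quasiconformal extensions. In Section \ref{s:adapted} we define the adapted modulus, bound it, and derive the equations of the flow on a tube. We deduce that eventually all components of the domain of discontinuity are uniform quasidiscs (Theorem \ref{thm:tubes}). In Section \ref{s:conv} we estimate the adapted modulus first on the frame and then inside the windows, and we prove Theorems \ref{thm:main} and \ref{thm:limit}.

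\section{Preliminaries}\label{s:prelim}

We fix a flow line $M_t=\HH^3/\Gamma_t$, with conformal boundary $X_t$ and Schwarzian $\phi_t$. We often omit $t$. Unless stated otherwise, the constants $C$ and $\kappa>0$, and those implicit in $O(\cdot)$, may depend on the flow line and on a length bound $L$ when there is one. They never depend on $t$ or on the curve under consideration.

\subsection{The gradient flow}
Let $\|\phi(z)\|=|\phi(z)|/\rho(z)$, and let $\|\phi\|_p$ be the $L^p$ norm of this function for the hyperbolic area. The Kraus--Nehari theorem \cite{Ne} gives
\begin{equation}\label{nehari}
\|\phi_t\|_\infty\le \tfrac32 .
\end{equation}
By \cite[Theorems 2.16 and 3.7]{BBB1}, the bending lamination has length at most $6\pi|\chi(\partial N)|$, and $V_C\le V_R+3\pi|\chi(\partial N)|$. Since $\frac{d}{dt}V_R(M_t)=-\|\phi_t\|_2^2$, it follows that
\begin{equation}\label{energy}
\sup_{t\ge0}V_C(M_t)<\infty,\qquad \int_0^\infty\|\phi_t\|_2^2\,dt<\infty .
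\end{equation}
We call the set of points of injectivity radius at least $\eps$ the \emph{$\eps$-thick part}.

\begin{lem}\label{lem:thick}
For every $\eps>0$, the supremum of $\|\phi_t(z)\|$ on the $\eps$-thick part of $X_t$ tends to $0$ as $t\to\infty$.
\end{lem}

\begin{proof}
Suppose that $t_n\to\infty$ and that $\|\phi_{t_n}(z_n)\|$ is bounded below at $\eps$-thick points $z_n$. By \eqref{energy} there are $t_n'$ with $t_n'-t_n\to0$ and $\|\phi_{t_n'}\|_2\to0$. By \eqref{nehari}, $\Gamma_{t_n}$ is conjugate to $\Gamma_{t_n'}$ by a quasiconformal homeomorphism $h_n$ of the sphere whose dilatation tends to $1$.

Let $f_n$ be a Riemann map from the unit disc $\DD$ onto a component of $\Omega(\Gamma_{t_n})$, sending $0$ to a lift of $z_n$. After M\"obius changes of coordinates, $f_n$ omits $\infty$, $f_n(0)=0$, $f_n'(0)=1$, and $h_n$ fixes $0,1,\infty$. Then $h_n\to\mathrm{id}$, and a subsequence of $f_n$ converges to a univalent map $f$ whose Schwarzian is non-zero at $0$.

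Let $\tilde f_n$ be a Riemann map onto $h_nf_n(\DD)$ fixing $0$. The maps $\tilde f_n^{-1}h_nf_n$ fix $0$ and have dilatation tending to $1$, so up to rotations they converge to the identity. Hence $\tilde f_n\to f$, and $\tilde f_n(0)$ eventually projects to the $\eps/2$-thick part of $X_{t_n'}$. So $\|\phi_{t_n'}\|_2$ is bounded below, a contradiction.
\end{proof}

\subsection{Windows}\label{ss:windows}
Let $\Sigma\subset N$ be the characteristic submanifold \cite{JS,Jo,CM}. Each component of $\Sigma$ is a solid torus or an $I$-bundle over a compact surface of negative Euler characteristic. An $I$-bundle meets $\partial N$ in its horizontal boundary. The frontier of $\Sigma$ consists of essential annuli, and every essential map of an annulus into $(N,\partial N)$ is homotopic, as a map of pairs, into $\Sigma$.

By a \emph{curve} we mean a primitive free homotopy class in $\partial N$. A \emph{frame curve} is the class of a boundary component of $\Sigma\cap\partial N$. A \emph{window surface} is a component $W$ of $\Sigma\cap\partial N$ with $\chi(W)<0$. An \emph{inner curve} is a non-peripheral curve of a window surface.

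A lift of a curve determines an element $\gamma\in\Gamma$ and a component $\Omega_1$ of $\Omega(\Gamma)$ preserved by $\gamma$. We denote by $\Omega_1,\dots,\Omega_k$ all the components preserved by $\gamma$, and by $\Gamma_j$ the stabilizer of $\Omega_j$ at the time under consideration. The valence $k$ depends only on the topology.

\begin{lem}\label{lem:top}
\begin{enumerate}
\item The element $\gamma$ is primitive in each $\Gamma_j$, and so defines a curve $\gamma_j$. If $\gamma=\delta^m$ in $\Gamma$ with $m\ge1$, then $m\le k$.
\item A curve has $k\ge2$ if and only if it is a frame curve or an inner curve. Such a curve crosses no frame curve.
\item An inner curve of $W$ has $k=2$. Both $\gamma_1$ and $\gamma_2$ are inner, and $\pi_1W$ preserves both $\Omega_1$ and $\Omega_2$. If $\gamma$ is a frame curve, then so is every $\gamma_j$.
\item There is $k_0\ge2$ such that $k\le k_0$ for all curves.
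\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\langle\delta\rangle$ be the maximal cyclic subgroup containing $\gamma$, with fixed points $0$ and $\infty$. The $\Omega_j$ project to essential annuli in the torus $\CC^*/\langle\delta\rangle$, which are pairwise disjoint or equal. They are therefore homotopic, so $\Gamma_j\cap\langle\delta\rangle$ does not depend on $j$. If $\gamma=\delta^m$, the components $\delta^i\Omega_1$ with $0\le i<m$ are distinct and preserved by $\gamma$.

(2) Two distinct components preserved by $\gamma$ give an essential map of an annulus, and conversely. So the claim follows from the properties of $\Sigma$ recalled above.

(3) The universal cover of the $I$-bundle is a product $\widetilde W\times I$. Its two ends lie in distinct components $\Omega_1,\Omega_2$, both preserved by $\pi_1W$. Choose $\alpha\in\pi_1W$ whose axis in $\Omega_1$ crosses that of $\gamma$. The axes of $\alpha$ in $\Omega_1$ and $\Omega_2$, with their endpoints, form a Jordan curve separating the fixed points of $\gamma$. A third $\gamma$-invariant component would avoid this curve and accumulate at both fixed points, which is impossible. The statement on frame curves follows from this and (2).

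(4) There are finitely many frame curves. For each of them $k$ is finite, because two lifts of one frame curve with the same fixed points differ by a power of $\delta$.
\end{proof}

\subsection{Thin tubes}\label{ss:tubes}
We write the annular cover of a closed geodesic of length $\ell$ as
\[A=\{w=u+iv:\ |v|<\pi/2\}/\ell\ZZ,\]
with the hyperbolic metric $|dw|/\cos v$. Its modulus is $\pi/\ell$. If $r$ is the hyperbolic distance to the core, then $\cos v=1/\cosh r$. We call the metric $|dw|$ \emph{flat}, and denote by $s=\pi/2-|v|$ the flat distance to the boundary.

The \emph{collar} is the set $U=\{r<r_0\}=\{s>s_0\}$, where $e^{-r_0}=\tanh(\ell/4)$ and $\sin s_0=\tanh(\ell/2)$. In particular $A\setminus U$ has flat area at most $\ell^2$. Collars of disjoint simple closed geodesics are embedded and disjoint \cite[Chapter 4]{Bu}.

The Schwarzian lifts to $\phi(w)\,dw^2$, with $\|\phi\|=|\phi(w)|\cos^2v$. We expand $\phi(w)$ in the modes $e^{2\pi inw/\ell}$ and denote its constant term by $a$. The argument with disjoint collars in the next proof is standard; compare \cite{Wo}.

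\begin{lem}\label{lem:modes}
Let $Q=\int_A|\phi-a|^2\cos^4v\,du\,dv$.
\begin{enumerate}
\item We always have $Q\le C\ell^2$.
\item If the geodesic is simple and $\ell\le L$, then $Q\le C\ell^2\|\phi\|_2^2$.
\item If $\ell\le1$ and $s\ge2\ell$, then $|\phi-a|\cos^2v\le C(s/\ell)^2e^{-2\pi s/\ell}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ell\le L$, so that $s_0\ge\kappa\ell$. The squared modulus of the $n$-th mode is proportional to $e^{-4\pi|n|s'/\ell}$, where $s'$ is the flat distance to one of the two boundary circles. For $n\neq0$,
\[\int_0^\pi e^{-4\pi|n|s'/\ell}\sin^4s'\,ds'\le C\int_0^{s_0}e^{-4\pi|n|s'/\ell}\sin^4s'\,ds' .\]
The modes are orthogonal on every horizontal circle, so
\[Q\le C\int_{A\setminus U}\|\phi\|^2\,du\,dv .\]
With \eqref{nehari} this gives (1) for $\ell\le1$. For $\ell\ge1$, orthogonality gives $Q\le C\ell\le C\ell^2$.

For (2), the last integral is at most $\|\phi\|_2^2$ times the supremum over $p\in\HH^2$ of $\sum\cosh^{-2}d$. The sum is over the lifts of the geodesic at distance $d\ge r_0$ from $p$. The collar of such a lift contains a ball of radius $\kappa$ whose centre is at distance at most $d-r_0+1$ from $p$. These balls are disjoint, and $e^{-2\,\mathrm{dist}(p,\cdot)}$ is integrable on $\HH^2$. So the sum is at most $Ce^{-2r_0}\le C\ell^2$.

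For (3), \eqref{nehari} bounds each term of the expansion by $C\ell^{-2}$ on the two circles $s=\ell$. Now sum the two geometric series and use $\cos v\le s$.
\end{proof}

\subsection{Quasiconformal extension}

\begin{thm}[Ahlfors--Weill \cite{AW}]\label{thm:AW}
Let $f$ be a Riemann map whose Schwarzian satisfies $\|\phi\|_\infty<1/2$. Then $f$ extends to a quasiconformal homeomorphism $\hat f$ of the sphere, in a way that commutes with composition by M\"obius maps. At the mirror image of $z$, its Beltrami coefficient has modulus $2\|\phi(z)\|$. In the coordinate $w$ of Section \ref{ss:tubes} it equals $2\phi(w)\cos^2v$, up to sign.
\end{thm}

Suppose that $f$ uniformizes $\Omega_j$ and that $\hat f$ is $K$-quasiconformal. Then $\hat f$ conjugates a Fuchsian group to $\Gamma_j$. If $\gamma\in\Gamma_j$ has translation length $\ell_j$ in $\Omega_j$, comparing the quotient tori gives
\begin{equation}\label{compare}
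K^{-1}\ell_j\le\ell_M(\gamma)\le K\ell_j .
\end{equation}

\begin{rem}\label{rem:round}
Let $t_n\to\infty$, and let $f_n$ be Riemann maps at times $t_n$ that send a base point to a fixed thick part. Suppose that the $\hat f_n$ are uniformly quasiconformal. By Lemma \ref{lem:thick}, their Beltrami coefficients tend to $0$ pointwise. So if $\hat f_n$ converges to a homeomorphism, the limit is a M\"obius map. After composition with suitable M\"obius maps, $\hat f_n$ converges uniformly to the identity.
\end{rem}

\section{Adapted modulus}\label{s:adapted}

\subsection{Definition and uniform bound}\label{ss:def}
Let $\gamma$ be a curve. We normalize it so that its repelling and attracting fixed points are $0$ and $\infty$. The torus $\TT=\CC^*/\langle\gamma\rangle$ contains the disjoint essential annuli $A_j=\Omega_j/\langle\gamma\rangle$. Write the Riemann map from the strip $\{|v|<\pi/2\}$ to $\Omega_j$ as $e^{F_j}$, with
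\[F_j(w+\ell_j)=F_j(w)+\cL .\]
The number $\cL$ does not depend on $j$, because the $A_j$ are homotopic in $\TT$. It is a branch of the complex length, and $\re\cL=\ell_M(\gamma)$. We set
\[\lambda=\frac{2\pi}{\cL}=y+ix,\qquad y_j=\frac{\pi}{\ell_j},\qquad c_j=\frac{\cL}{\ell_j}=\frac{2y_j}{\lambda}.\]
In the coordinate $\zeta=(\log z)/\cL$, the torus is $\CC/(\ZZ+i\lambda\ZZ)$. Thus $y$ is the modulus of the family of its loops homotopic to the core of $A_j$, and $y_j$ is the modulus of $A_j$.

\begin{defi}\label{def:D}
The \emph{adapted modulus} of $\gamma$ is $D=D(\gamma)=y-\sum_{j=1}^ky_j$.
\end{defi}

The inequality $D\ge0$ is a form of Bers' inequality, see \cite{Mc}. We need the identity behind it. Let $G_j=F_j'/c_j-1$, which is a periodic holomorphic function with zero constant term. Let $|E|$ be the area of $E=\TT\setminus\bigcup A_j$ in the coordinate $\zeta$. In this coordinate $\TT$ has area $y$, and $A_j$ has area $\ell_j^{-2}\int|1+G_j|^2\,du\,dv$. Hence
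\begin{equation}\label{area}
D=|E|+\sum_{j=1}^k\frac1{\ell_j^2}\int_{A_j}|G_j|^2\,du\,dv .
\end{equation}
In particular $|c_j|\le 2y_j/y\le2$.

The next bound uses the principle, familiar from \cite{Br,Mi}, that the boundary of a Margulis tube contributes to the volume of the convex core.

\begin{thm}\label{thm:bounded}
There is a universal constant $C$ such that, for every $M\in CC(N)$ and every curve,
\[0\le D\le Ck\,(V_C(M)+|\chi(\partial N)|).\]
In particular, $D$ is bounded along a flow line, uniformly over all curves.
\end{thm}

\begin{proof}
Fix $h_0\ge1$ such that $2/h_0$ is a Margulis constant for $\HH^3$. If $|\cL|\ge1/(2h_0)$, then $D\le|\lambda|\le4\pi h_0$. So assume that $|\cL|<1/(2h_0)$.

The torus is foliated by the circles $\im\zeta=\text{const}$, of length $1$. Let $B\subset\mathbb R/y\ZZ$ be the set of heights of the circles that meet the limit set. Every other circle lies in some $A_j$. By the length--area inequality, the heights of the circles contained in $A_j$ have measure at most $y_j$. So $|B|\ge D$.

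Let $(\zeta,h)$ denote the point of the upper half-space lying over $z=e^{\cL\zeta}$ at height $h|\cL||z|$. In these coordinates the metric is
\[\frac{|d\zeta|^2}{h^2}+\Big(\frac{dh}{h}+\re(\cL\,d\zeta)\Big)^2,\]
and $\gamma$ acts by $\zeta\mapsto\zeta+1$. Consider the set $Z=\{\im\zeta\in B,\ h_0\le h\le2h_0\}$. Its quotient by $\langle\gamma\rangle$ has volume $3|B|/(8h_0^2)$.

Each point of $Z$ is moved by $\gamma$ by less than $2/h_0$. By the Margulis lemma and Lemma \ref{lem:top}(1), the map $Z/\langle\gamma\rangle\to M$ is at most $k$-to-one. Each point of $Z$ is also within distance $1$ of a vertical geodesic ending in the limit set, and hence of the convex hull.

Finally, if $b$ is the length of the bending lamination, the $1$-neighbourhood of the convex core has volume
\[V_C+\pi|\chi(\partial N)|\big(1+\tfrac12\sinh2\big)+\tfrac12b\sinh^21 .\]
Since $b\le6\pi|\chi(\partial N)|$, the bound follows. The last statement follows from \eqref{energy} and Lemma \ref{lem:top}(4).
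\end{proof}

\subsection{The Schwarzian on a tube}
Let $a_j$ be the constant term of $\phi$ on $A_j$. We now subtract the rotation-invariant part of the Schwarzian and bound what remains by $D$.

\begin{prop}\label{prop:ode}
Along the flow,
\begin{equation}\label{ode}
\dot y_j=y_j\re a_j,\qquad \dot\lambda=\sum_{j=1}^ky_j\bar a_j+O(\sqrt D).
\end{equation}
Moreover, if $\ell_j\le L$, then
\begin{equation}\label{tube}
y_j\Big|a_j-\frac12(1-c_j^2)\Big|\le CDe^{-1/\ell_j}.
\end{equation}
\end{prop}

\begin{proof}
The deformation is given by $\mu=-\bar\phi/\rho$. On $A_j$ it equals $-\overline{\phi(w)}\cos^2v$, so $\int_{A_j}\mu\,du\,dv=-\frac\pi2\ell_j\bar a_j$. The variational formulas for the length and the complex length \cite{Ga} are
\[\dot\ell_j=\frac2\pi\re\int_{A_j}\mu\,du\,dv,\qquad \dot\cL=\frac1\pi\int_\TT\mu\,\frac{dz^2}{z^2}.\]
The first gives $\dot y_j=y_j\re a_j$. The second gives
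\[\dot\lambda=-\sum_j\frac{2}{\ell_j^2}\int_{A_j}\mu\,(1+2G_j+G_j^2)\,du\,dv+O(|E|).\]
The term $1$ contributes $y_j\bar a_j$. By \eqref{nehari} and \eqref{area}, the terms $G_j^2$ and $|E|$ contribute $O(D)$. Since $G_j$ has zero constant term, we may replace $\phi$ by $\phi-a_j$ in the remaining integral. By Cauchy--Schwarz, Lemma \ref{lem:modes}(1) and \eqref{area}, it contributes $O(\sqrt D)$. As $D$ is bounded, this proves \eqref{ode}.

For \eqref{tube} we drop the index $j$. The Fuchsian coordinate $e^w$ has Schwarzian $-\frac12$, so
\[\phi(w)=\Big(\frac{F''}{F'}\Big)'-\frac12\Big(\frac{F''}{F'}\Big)^2+\frac12\big(1-F'^2\big).\]
Denoting by $\langle\cdot\rangle$ the average over the core $v=0$, we get
\[a-\frac12(1-c^2)=-\frac{c^2}2\langle G^2\rangle-\frac12\Big\langle\frac{G'^2}{(1+G)^2}\Big\rangle .\]
By \eqref{area}, the $n$-th Fourier coefficient of $G$ has squared modulus at most $2\pi|n|D/\sinh(2\pi^2|n|/\ell)$. Hence $|G|+|G'|\le C\sqrt D\,\ell^{-1}e^{-\pi^2/\ell}$ on the core. The map $F$ is univalent, so by Koebe's distortion theorem $|F'|$ varies by a bounded factor along the core. Since $\langle F'\rangle=c$, we get $|1+G|\ge\kappa$ there. This gives \eqref{tube}.
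\end{proof}

\begin{rem}
For a compressible curve one has $\cL=2\pi i$. Then $\frac12(1-c^2)$ becomes $\frac12(1+4\pi^2/\ell^2)$, the coefficient found in \cite{CG} and used in \cite{Gi}.
\end{rem}

\begin{lem}\label{lem:c}
Let $0<\eps<L$. As $t\to\infty$, we have $c_j\to1$ uniformly over all curves and indices with $\eps\le\ell_j\le L$.
\end{lem}

\begin{proof}
A primitive closed geodesic with length in $[\eps,L]$ lies in a thick part that depends only on $\eps$ and $L$. Consider a sequence of such geodesics at times $t_n\to\infty$, with lengths converging to $\ell$. By Lemma \ref{lem:thick}, $\phi(w)\to0$ locally uniformly on the strip. So there are M\"obius maps $m_n$ with $m_n\circ e^{F_j}\to e^w$.

The conjugates $m_n\gamma m_n^{-1}$ converge to $z\mapsto e^\ell z$, so their repelling and attracting fixed points converge to $0$ and $\infty$. We may therefore take $m_n$ to fix $0$ and $\infty$. Then $F_j'\to1$, and so $c_j\to1$.
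\end{proof}

\subsection{The flow on a long tube}

\subsubsection{Toy model}
Suppose first that $D=0$. Then the $F_j$ are affine, the $\Omega_j$ are spiral sectors, and there are no error terms in Proposition \ref{prop:ode}. Put
\[p_j=\frac{y_j}y,\qquad \xi=\frac xy,\qquad S=\sum_jp_j^3,\qquad \theta(\xi)=\frac{1-\xi^2}{(1+\xi^2)^2}.\]
Then $c_j=2p_j/(1+i\xi)$ and $\re c_j^2=4p_j^2\theta(\xi)$. The equations become
\begin{equation}\label{toy}
\frac{\dot y_j}{y_j}=\frac12-2p_j^2\theta(\xi),\qquad \frac{\dot y}{y}=\frac12-2S\theta(\xi),\qquad \dot\xi=-\Big(\frac12+\frac{2S}{1+\xi^2}\Big)\xi .
\end{equation}
So $\xi\to0$, and once $|\xi|<1$ the ratios $y_i/y_j$ move towards $1$. Hence $c_j\to2/k$ and $\dot y/y\to\frac12-\frac2{k^2}$. This rate is negative for $k=1$, zero for $k=2$ and positive for $k\ge3$.

\subsubsection{General case}
In general a curve may be short in only some of the components that it preserves. We show that the model applies to those components, and that eventually they are all of them.

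\begin{thm}\label{thm:tubes}
There are $T$ and $\eps_1>0$ with the following properties.
\begin{enumerate}
\item For $t\ge T$ we have $\|\phi_t\|_\infty\le\frac12-\frac1{k_0^2}$.
\item For $t\ge T$, every curve shorter than $\eps_1$ on $X_t$ has valence at least $2$.
\item If a curve satisfies $\ell_1\to0$ as $t\to\infty$, then $c_j\to2/k$ for all $j$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\eta>0$ be small and put $Y=1/\eta$. The constants in this proof do not depend on $\eta$. By Lemma \ref{lem:c} there is $T_0$ such that, for $t\ge T_0$ and all curves,
\begin{equation}\label{gap}
\pi\le y_j\le Y\quad\Longrightarrow\quad|c_j-1|\le\eta .
\end{equation}
For a given curve let $J=\{j:y_j>\pi\}$. We claim that there is $T_1$ such that, for $t\ge T_1$, every curve with $y>Y$ satisfies
\begin{equation}\label{claim}
|J|\ge2,\qquad c_j=\frac2{|J|}+O(\eta)\quad\text{for }j\in J .
\end{equation}

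Fix a curve, and let $I$ be a maximal interval in $[T_0,\infty)$ on which $y>Y$. On $I$ no index satisfies $\pi\le y_j\le Y/4$, since this would give $|c_j|\le1/2$, contrary to \eqref{gap}. So $J$ is constant on $I$, and $y_j>Y/4$ for $j\in J$. By Theorem \ref{thm:bounded}, $\sum_Jp_j=1+O(\eta)$. In particular $J$ is not empty.

The indices outside $J$ contribute $O(1)$ to \eqref{ode}, because $|a_j|\le3/2$. So \eqref{toy} holds on $I$ for $j\in J$, with $S$ summed over $J$. The errors are $O(\eta)$ in the first two equations and $O(\eta(1+|\xi|))$ in the third. Let $\Delta=\max_{i,j\in J}\log(y_i/y_j)$. Almost everywhere on $I$ we get
\[\frac d{dt}|\xi|\le-\frac14|\xi|+C\eta,\qquad\text{and}\qquad \dot\Delta\le-\kappa\,(1-e^{-2\Delta})+C\eta\quad\text{if }|\xi|\le\tfrac12 .\]
It follows that a bound $|\xi|+\Delta=O(\eta)$ persists on $I$ once it holds, and that it holds eventually if $I$ is unbounded. This bound gives $c_j=2/|J|+O(\eta)$.

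Suppose that $I$ does not contain $T_0$. At its left endpoint $y=Y$, so \eqref{gap} applies to all $j\in J$. This gives $\xi=O(\eta)$ and $p_j=\frac12+O(\eta)$, and hence $|J|=2$. So \eqref{claim} holds on all of $I$.

Only finitely many curves have $y>Y$ at time $T_0$, since for each of them some $\gamma_j$ is shorter than $1$. So only finitely many intervals contain $T_0$. If such an interval is unbounded, then $|J|\ge2$, since otherwise $\dot y/y\le-1$ eventually. So \eqref{claim} holds on it eventually. We take $T_1$ larger than these finitely many times and than the endpoints of the bounded intervals containing $T_0$. This proves the claim.

Part (2) follows, with $\eps_1=\pi/Y$. For (1), note that a point of sufficiently small injectivity radius lies in the collar of a curve with $\ell_1<\eps_1$, at a place where $s/\ell_1$ is as large as we wish. There Lemma \ref{lem:modes}(3), \eqref{tube} and \eqref{claim} give
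\[\|\phi\|\le|a_1|+\eta\le\frac12-\frac2{k_0^2}+C\eta .\]
On the remaining thick part $\|\phi_t\|\to0$ by Lemma \ref{lem:thick}. Taking $\eta$ small proves (1).

By (1) and Theorem \ref{thm:AW}, the inequalities \eqref{compare} hold for $t\ge T$ with $K=k_0^2$. So if $\ell_1\to0$, then $\ell_j\to0$ for all $j$, and eventually $|J|=k$. Part (3) follows from \eqref{claim}, since $\eta$ is arbitrary.
\end{proof}

From now on $t\ge T$ and $K=k_0^2$, so that every component of $\Omega(\Gamma_t)$ is a $K$-quasidisc. We record the form of the equations that we will use. Write $y_{\min}$ and $y_{\max}$ for the smallest and largest $y_j$. Inequalities for their derivatives hold almost everywhere.

\begin{lem}\label{lem:minmax}
Suppose that $k\ge2$ and that $\ell_j\le L$ for all $j$. Then
\begin{equation}\label{min}
\dot y_{\min}\ge\frac{y_{\min}}{2y}\,(y-2y_{\min})-CDe^{-y_{\min}/\pi}.
\end{equation}
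If $k=2$, then also
\begin{equation}\label{max}
\frac d{dt}x^2\le-\kappa x^2+CD,\qquad \dot y_{\max}\le C(D+x^2).
\end{equation}
\end{lem}

\begin{proof}
We use Proposition \ref{prop:ode}. Since $2y_{\min}\le y$, the index of $y_{\min}$ satisfies $\re c_j^2\le(2y_{\min}/y)^2\le2y_{\min}/y$. This gives \eqref{min}.

The imaginary part of \eqref{ode} is
\[\dot x=-\frac{4y\sum y_j^3}{|\lambda|^4}\,x+O(\sqrt D).\]
By \eqref{compare} we have $|\lambda|\le2Ky_j$, so the coefficient of $-x$ is at least $1/(4K^4)$. This gives the first inequality in \eqref{max}.

Finally, when $k=2$ we have $1-D/y\le2y_{\max}/y\le2$. Since $\theta(\xi)\ge1-3\xi^2$, the index of $y_{\max}$ satisfies $1-\re c_j^2\le2D/y+12\xi^2$. So $\dot y_{\max}\le CD+6x^2/y$, and $y\ge\pi/L$.
\end{proof}

\section{Convergence of the flow}\label{s:conv}

\subsection{Curves of the frame}
We first show that two components cannot fill the sphere on both sides of a frame curve.

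\begin{lem}\label{lem:frame}
Let $\beta$ be a frame curve. Then $\ell_j\to0$ for all $j$. If $k=2$, then moreover $\liminf_{t\to\infty}D(\beta)>0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:top}(2), no element of $\Gamma_1\cap\Gamma_2$ has an axis in $\Omega_1$ crossing that of $\beta$. We will contradict this with the following observation.

Let $t_n\to\infty$, and let $f_n\colon\DD\to\Omega_1$ be Riemann maps sending $0$ to a fixed thick part. Suppose that, in suitable coordinates on the sphere,
\begin{enumerate}
\item[(a)] $\hat f_n$ converges uniformly to a M\"obius map, and
\item[(b)] the spherical area of the complement of $\Omega_1\cup\Omega_2$ tends to $0$.
\end{enumerate}
The surfaces $\Omega_1/\Gamma_1$ have constant area. So along a subsequence the groups $f_n^{-1}\Gamma_1f_n$ converge geometrically to a lattice $\Gamma_\infty$. Suppose that $g_n\in\Gamma_1$ and that $f_n^{-1}g_nf_n$ converges. By (a), $g_n$ converges. By (a) and (b), the area of $\Omega_2$ is bounded below, and hence so is that of $g_n\Omega_2$. As $g_n\Omega_2$ is disjoint from $\Omega_1$, it meets $\Omega_2$ for large $n$, by (b). So $g_n\in\Gamma_1\cap\Gamma_2$ for large $n$.

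Suppose now that $\ell_1\ge\eps$ at times $t_n\to\infty$. By \eqref{compare}, $\ell_2$ is also bounded below. By Theorem \ref{thm:tubes}(2) and Lemma \ref{lem:top}, the frame curves $\beta_1$ and $\beta_2$ cross no curve shorter than $\eps_1$. So their geodesics lie in a fixed thick part.

For $j=1,2$, take the Riemann map from the right half-plane onto $\Omega_j$ that fixes the endpoints $0$ and $\infty$ of $\beta$ and sends $1$ to the unit circle. The extensions of these maps form a compact family. By Remark \ref{rem:round}, they subconverge to rotations. So $\Omega_1$ and $\Omega_2$ converge to disjoint half-planes bounded by lines through $0$. Such half-planes are complementary, so (a) and (b) hold. The lattice $\Gamma_\infty$ contains a hyperbolic element whose axis crosses the limit of the axis of $\beta$. Its approximants give the contradiction. Hence $\ell_1\to0$, and so $\ell_j\to0$ for all $j$.

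Next let $k=2$, and suppose that $D\to0$ at times $t_n\to\infty$. Choose one side of the strip, and a point $w_n$ at flat distance $\ell_1$ from it. This point projects to a fixed thick part. We use the coordinates
\[\omega=\frac{w-w_n}{\ell_1}\quad\text{on the strip},\qquad z'=\frac{ze^{-F_1(w_n)}-1}{\cL}\quad\text{on the sphere}.\]
In the coordinate $\omega$ the strips converge to a half-plane. By \eqref{area}, $G_1\to0$ locally uniformly there. Since $\cL\to0$, the Riemann map, read in these coordinates, converges to the identity. With Remark \ref{rem:round} this gives (a).

On a disc $\{|z'|\le R\}$, the coordinate $\zeta$ differs from $z'$ by a constant plus a term that tends to $0$ in $C^1$. This disc covers each point of $\TT$ at most $2R+3$ times. Since $|E|\le D\to0$, we get (b).

In the limit $\beta$ becomes the parabolic element $\omega\mapsto\omega+1$. A hyperbolic element of $\Gamma_\infty$ has finite fixed points in the coordinate $\omega$. So for large $n$ the group $\Gamma_1\cap\Gamma_2$ contains an element with both fixed points on the chosen side of the axis of $\beta$. Along a further subsequence, the same holds for the other side. A product of high powers of these two elements has an axis crossing that of $\beta$, which is again a contradiction.
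\end{proof}

\begin{prop}\label{prop:frame}
Every frame curve satisfies $\ell_j\le C/t$ for all $j$ and all large $t$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:frame}, we have $y_{\min}\to\infty$, and there is $\kappa>0$ with $y-2y_{\min}\ge\kappa$ for large $t$. Indeed, this difference is at least $D$ if $k=2$, and at least $y_{\min}$ if $k\ge3$. Then \eqref{min} gives
\[\dot y_{\min}\ge\frac{\kappa\,y_{\min}}{2(2y_{\min}+\kappa)}-o(1)\ge\frac\kappa5\]
for large $t$.
\end{proof}

\subsection{Curves inside a window}
For an inner curve, the adapted modulus is of second order in the gradient.

\begin{thm}\label{thm:quadratic}
For every $L$ there is $C$ such that, for all large $t$, every simple inner curve with $\ell_1\le L$ satisfies
\[D\le C\big(\|\phi_t\|_2^2+t^{-2}\big).\]
\end{thm}

\begin{proof}
Let $\Omega^*$ be the exterior of $\Omega_1$. It is a $K$-quasidisc containing $\Omega_2$. Let $y^*=\pi/\ell^*$ be the modulus of $A^*=\Omega^*/\langle\gamma\rangle$. We bound separately the two terms of
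\[D=(y-y_1-y^*)+(y^*-y_2).\]

\emph{The first term.} We use a length--area argument of Gr\"otzsch type. Write $\ell=\ell_1$. By Theorem \ref{thm:AW}, the torus $\TT$ is obtained from $\CC/(\ell\ZZ+2\pi i\ZZ)$ by a Beltrami coefficient $\nu$. This coefficient vanishes on the annulus corresponding to $A_1$. On the complementary annulus, which corresponds to $A^*$, it is the reflection of $\pm2\phi\cos^2v$.

Let $\nu_0(v)$ be the average of $\nu$ over the horizontal circle of height $v$. The map $u+iv\mapsto u+g(v)$, where $g'=i(1-\nu_0)/(1+\nu_0)$, is uniformly bi-Lipschitz and has Beltrami coefficient $\nu_0$. Its image is a flat torus made of two straight annuli of circumference $\ell$. The first has modulus $y_1$, and we denote by $\sigma$ the area of the second. So $\TT$ is obtained from this torus by a Beltrami coefficient $\nu'$ supported on the second annulus. The modulus $|\nu'|$ is bounded away from $1$, and
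\[\int|\nu'|^2\le C\int|\nu-\nu_0|^2\le C\ell^2\|\phi_t\|_2^2\]
by Lemma \ref{lem:modes}(2).

With respect to $\nu'$, the horizontal and vertical coordinate forms have energies $Q_-$ and $Q_+$ on the second annulus, where
\[Q_\pm=\int\frac{|1\pm\nu'|^2}{1-|\nu'|^2}.\]
The number $\ell^2y$ is the least energy of a closed $1$-form on $\TT$ with period $\ell$ along $\gamma$. So $\ell^2y\le\ell^2y_1+Q_-$. The number $1/y^*$ is the least energy of a function on $A^*$ with boundary values $0$ and $1$. So $\ell^2y^*\ge\sigma^2/Q_+\ge2\sigma-Q_+$. Therefore
\[\ell^2(y-y_1-y^*)\le Q_-+Q_+-2\sigma=\int\frac{4|\nu'|^2}{1-|\nu'|^2}\le C\ell^2\|\phi_t\|_2^2 .\]

\emph{The second term.} Let $W$ be the window surface containing $\gamma$, and let $H=\pi_1W$. The group $H$ preserves $\Omega_1$, $\Omega_2$ and $\Omega^*$. If $W$ is closed, then $\Omega_2=\Omega^*$ and the term vanishes. So assume that $W$ has boundary.

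The extension of Theorem \ref{thm:AW} gives a $K$-quasiconformal homeomorphism between $\Omega_1/H$ and $\Omega^*/H$. So on $\Omega^*/H$ the geodesic $\gamma$ is simple and non-peripheral, and $\ell^*\le KL$. By Proposition \ref{prop:frame}, the geodesics bounding the funnels of $\Omega^*/H$ have length at most $C/t$. Each funnel lifts to half-planes $\Pi\subset\Omega^*$, bounded by axes of peripheral elements of $H$.

We claim that $\Omega^*\setminus\Omega_2$ lies within a bounded distance of the union of these half-planes, in the hyperbolic metric of $\Omega^*$. Let $\beta\in H$ be peripheral, and place its fixed points at $0$ and $\infty$. Take Riemann maps $f_2$ and $f^*$ from the right half-plane onto $\Omega_2$ and $\Omega^*$ that fix $0$ and $\infty$. Both extend to uniformly quasiconformal homeomorphisms of the sphere. The composition $h=(f^*)^{-1}f_2$ fixes $0$ and $\infty$ and maps the right half-plane into itself. By quasisymmetry, for $r>0$ the right half-plane contains the disc of radius $\kappa|h(r)|$ about $h(r)$.

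So the axis of $\beta$ in $\Omega_2$ stays at bounded distance from its axis in $\Omega^*$. The axes in $\Omega_2$ of the peripheral elements bound the convex hull, in $\Omega_2$, of the limit set of $H$. Each component of the complement of this hull in $\Omega^*$ lies between one such axis and the ideal boundary of the corresponding $\Pi$. This proves the claim.

We now work in the flat coordinate of $A^*$. Let $d_\Pi$ be the hyperbolic distance from $\Pi$ to the axis of $\gamma$. By the claim, $A^*\setminus A_2$ is covered by flat half-discs of radii $r_\Pi=Ce^{-d_\Pi}$, centred on the boundary of $A^*$. There is one half-disc for each $\Pi$ modulo $\langle\gamma\rangle$.

The collar of $\partial\Pi$ has width at least $\log t-C$. So it contains a hyperbolic unit ball whose centre is at distance at most $d_\Pi-\log t+C$ from the axis of $\gamma$. This ball has flat area at least $\kappa t^2e^{-2d_\Pi}$. The balls embed disjointly in $A^*$, outside the collar of $\gamma$, and the complement of that collar has flat area at most $\ell^{*2}$. Hence
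\[\sum_\Pi r_\Pi^2\le C\ell^{*2}t^{-2}.\]

Let $s'\in(0,\pi)$ be the flat distance to the lower boundary of $A^*$. Define $b_-(u)$ as the supremum of $\max(0,2r_\Pi-|u-u_\Pi|)$ over the half-discs on the lower boundary, where $u_\Pi$ is the centre. Define $b_+$ in the same way for the upper boundary. These functions are $1$-Lipschitz, they are at most $\pi/4$ for large $t$, and $\int(b_-+b_+)\,du\le4\sum r_\Pi^2$.

The annulus $\{b_-<s'<\pi-b_+\}$ is contained in $A_2$. On it, consider the function equal to $s'/\pi$ for $2b_-\le s'\le\pi-2b_+$, and extended affinely in $s'$ to the boundary values $0$ and $1$. Its gradient has norm at most $1$, so
\[\frac1{y_2}\le\frac{\ell^*}\pi+\int(b_-+b_+)\,du\le\frac1{y^*}+C\ell^{*2}t^{-2}.\]
Multiplying by $y_2y^*\le\pi^2/\ell^{*2}$ gives $y^*-y_2\le Ct^{-2}$.
\end{proof}

\begin{prop}\label{prop:inner}
For every $L$ there is $T_L$ with the following property. If a simple inner curve satisfies $\ell_1\le L$ at some time $t_0\ge T_L$, then $\ell_1$, $\ell_2$ and $\cL$ converge to the same positive real number as $t\to\infty$.
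\end{prop}

\begin{proof}
Put $L'=2K^2L$. By \eqref{compare}, $y_{\min}(t_0)\ge2\pi/L'$. As long as $y_{\min}\ge\pi/L'$, Theorem \ref{thm:quadratic} and \eqref{min} give
\[\dot y_{\min}\ge-CD\ge-C\big(\|\phi_t\|_2^2+t^{-2}\big).\]
By \eqref{energy}, we can choose $T_L$ so that the integral of the right-hand side over $[T_L,\infty)$ exceeds $-\pi/L'$. Then $y_{\min}>\pi/L'$ for all $t\ge t_0$, and $D$ is integrable on $[t_0,\infty)$.

By the first inequality in \eqref{max}, $x^2$ is integrable too. By the second, $\dot y_{\max}$ is bounded above by an integrable function. So $y_{\max}$ is bounded, and $y_{\min}$ and $y_{\max}$ both converge to finite positive limits. By Lemma \ref{lem:c}, $c_1$ and $c_2$ tend to $1$. Hence the two limits agree, and $\cL$ has the same limit as $\ell_1$ and $\ell_2$.
\end{proof}

\subsection{The limit of the flow}

\begin{thm}\label{thm:main}
Let $\gamma$ be an essential simple closed curve on $\partial N$, of valence $k$.
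\begin{enumerate}
\item If $\gamma$ is not a frame curve, then $\liminf_{t\to\infty}\ell_{M_t}(\gamma)>0$.
\item If $\gamma$ is a frame curve and $k=2$, then $C^{-1}\le t\,\ell_{M_t}(\gamma)\le C$ for large $t$.
\item If $\gamma$ is a frame curve and $k\ge3$, then $\frac1t\log\ell_{M_t}(\gamma)\to-\frac12+\frac2{k^2}$.
\end{enumerate}
In particular, Conjecture \ref{conj} holds.
\end{thm}

\begin{proof}
By \eqref{compare}, we may replace $\ell_{M_t}(\gamma)$ by $\ell_1$.

(1) If $k=1$, then $\ell_1\ge\eps_1$ for large $t$, by Theorem \ref{thm:tubes}(2). Otherwise $\gamma$ is inner. Then either $\ell_1>1$ for all $t\ge T_1$, with $T_1$ as in Proposition \ref{prop:inner}, or $\ell_1$ has a positive limit.

(2) The upper bound is Proposition \ref{prop:frame}. Since $D$ is bounded, \eqref{max} shows first that $x$ is bounded, and then that $\dot y_{\max}\le C$. This gives the lower bound.

(3) By Lemma \ref{lem:frame} and Theorem \ref{thm:tubes}(3), $c_1\to2/k$. By Proposition \ref{prop:ode}, $\dot y_1/y_1\to\frac12(1-4/k^2)$.
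\end{proof}

To identify the limit we recall two facts. First, the Weil--Petersson completion of $\mathcal T(\partial N)$ is the augmented Teichm\"uller space \cite{Ma}. So a path converges to a point in the stratum of a multicurve exactly when the lengths of its components tend to $0$ and the hyperbolic structures on the complementary pieces converge to complete structures of finite area.

Second, let $P$ be a component of the closure of $N\setminus\Sigma$ with non-cyclic fundamental group, and let $\mathcal A=P\cap\Sigma$. We call $P$ an \emph{acylindrical piece}, since $(P,\mathcal A)$ is an acylindrical pared manifold. By Thurston's hyperbolization theorem, it has a hyperbolic structure $M_P$ of finite volume, with totally geodesic boundary and cusps along $\mathcal A$. By the relative compactness theorem of Thurston and Morgan--Shalen \cite{Th,MS}, the restrictions to $\pi_1P$ of the discrete faithful representations of $\pi_1N$ form a relatively compact set up to conjugation.

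\begin{thm}\label{thm:limit}
The path $X_t$ converges in the Weil--Petersson completion of $\mathcal T(\partial N)$ to a point of the stratum of the window frame. Moreover, up to conjugation:
\begin{enumerate}
\item for each window surface $W$, the holonomy of $\pi_1W$ converges to a Fuchsian representation, which uniformizes the limit structure on $W$;
\item for each acylindrical piece $P$, the holonomy of $\pi_1P$ converges to that of $M_P$, and the limit structure on $\partial P\setminus\mathcal A$ is that of $\partial M_P$.
\end{enumerate}
\end{thm}

\begin{proof}
The frame curves are pinched, by Lemma \ref{lem:frame}. Up to isotopy, the complementary pieces of negative Euler characteristic are the window surfaces and the components of the surfaces $\partial P\setminus\mathcal A$.

(1) For large $t$, the boundary of $W$ is short. So by Bers' theorem, $W$ has at each such time a pants decomposition whose lengths are bounded by a constant $L$. Choose one at a time larger than $T_L$. By Proposition \ref{prop:inner}, the lengths of its curves converge to positive limits.

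These lengths are then bounded above and below. So there is $L'$ such that, at every large time, we can choose two transverse simple curves of length at most $L'$ for each pants curve, in such a way that all these lengths determine the Fenchel--Nielsen coordinates of $W$ (see \cite[Theorem 10.7]{FM}). Choose them at a time larger than $T_{L'}$. Their lengths also converge, by Proposition \ref{prop:inner}. So the structure on $W$ converges to one of finite area. By Remark \ref{rem:round}, the holonomy of $\pi_1W$ converges to the corresponding Fuchsian representation.

(2) Let $t_n\to\infty$. After passing to a subsequence and conjugating, the holonomies of $\pi_1P$ converge to a representation $\varrho$, which is discrete and faithful. The cores of $\mathcal A$ are parabolic for $\varrho$. It suffices to identify $\varrho$ and the limit structure along a further subsequence.

Let $Z$ be a component of $\partial P\setminus\mathcal A$. By \eqref{compare}, each curve of $Z$ has bounded length on $X_{t_n}$. So we may assume that the structure on $Z$ converges to a finite area structure $X_Z$. Consider a lift of $Z$ to the universal cover of $P$, and the component of $\Omega(\Gamma_{t_n})$ containing it. By Remark \ref{rem:round}, after a M\"obius change of coordinates this component converges to a round disc, on which $\pi_1Z$ acts in the limit with quotient $X_Z$. These changes of coordinates are bounded, since they conjugate one convergent sequence of non-elementary groups to another. So the component converges to a round disc in the original coordinates.

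Distinct lifts of components of $\partial P\setminus\mathcal A$ lie in distinct components of $\Omega(\Gamma_{t_n})$, because the annuli of $\mathcal A$ are essential. So we obtain a $\varrho$-invariant family of pairwise disjoint round discs. Remove from $\HH^3$ the open half-spaces that they bound. The quotient of the remaining convex set is a hyperbolic manifold $M'$ with totally geodesic boundary $\bigsqcup X_Z$, and it is homotopy equivalent to $P$.

Each annulus of $\mathcal A$ corresponds to a rank one cusp of $M'$, lying between two tangent discs. Cutting off these cusps, we obtain an embedded closed surface which is the image of $\partial P$ under a homotopy equivalence $P\to M'$. This surface is null-homologous, so it bounds a compact region. Hence $M'$ has finite volume, and the homotopy equivalence extends to one between the doubles of $M_P$ and $M'$. By Mostow--Prasad rigidity, $M'$ is isometric to $M_P$ compatibly with the markings. This identifies both $\varrho$ and the $X_Z$.
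\end{proof}

When $N$ is a product over a closed surface, the window frame is empty and both boundary components are window surfaces. We obtain the following.

\begin{cor}\label{cor:qf}
Every flow line of the renormalized volume in the quasi-Fuchsian space of a closed surface converges to a Fuchsian manifold.
\end{cor}

\end{document}
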